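# Asymptotics of the Number of Hamilton Decompositions via Chaos Decomposition

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider the ways of splitting the edges of the complete graph on $n=2m+1$ vertices into $m$ Hamilton cycles. Their number was known up to a factor $\exp(o(n^2))$. We determine it up to a factor $1+o(1)$. We also show that, outside two short extreme ranges, the union of a prescribed number of cycles from a random decomposition is asymptotically a uniform regular graph. The proofs use a chaos decomposition of the number of Hamilton cycles in a graph with a spectral gap, modelled on the decomposition of random permanents by Harchaoui, Liu and Pal. It is combined with a sharp second moment bound for Hamilton decompositions of sparse random regular graphs.

## 1. Introduction

Consider the complete graph $K_n$ on $[n]=\{1,\dots,n\}$, where $n=2m+1$. A *Hamilton decomposition* is an unordered partition of its edges into $m$ Hamilton cycles. Walecki's construction [20] shows that one exists. This paper determines the asymptotic behavior of their number $\mathrm{HD}_n$:
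$$
\mathrm{HD}_n\sim e^{-5/12}\,\frac{((2m)!)^{m}\,(m!)^{2m}}{m^{m(2m+1)}}.\tag{1}
$$

**Counting decompositions.** Kühn and Osthus [17] proved that Hamilton decompositions exist in dense robust expanders that are regular of even degree. Glebov, Luria and Sudakov [9] showed that an $r$-regular graph with even $r\ge cn$, $c>1/2$, has $((1+o(1))r/e^2)^{nr/2}$ of them; see [8] for oriented graphs. To our knowledge this is the best previous estimate even for $K_n$, and it leaves a factor $\exp(o(n^2))$ undetermined. Formulas with relative error $o(1)$ are available for some related structures with few parts, such as Latin rectangles with $o(n)$ rows [10, 18] and certain partitions of $K_n$ into regular factors [12]. In (1) there are linearly many parts, and each must be connected.

**Random regular graphs.** For fixed degree, the number of Hamilton cycles in a random regular graph is governed by its short cycles [14, 25]. Kim and Wormald [15] obtained Hamilton decompositions in every fixed even degree at least four, from a second moment calculation in degree four and contiguity. We need a second moment that is sharp when the degree grows like a power of $n$. We also use the link between concentration of counts and couplings of different degrees, as in [13].

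**Permanents and chaos decomposition.** Harchaoui, Liu and Pal [11] study the average of $\prod_i\xi(X_i,Y_{\sigma_i})$ over all permutations $\sigma$, where $\xi$ has unit marginals. They expand in powers of $\xi-1$, control high orders by the spectral gap, and identify a Gaussian leading term with a determinantal factor. They then read the average as a likelihood ratio and change the measure. We follow this plan for the average over *cyclic* permutations. Since we multiply about $n/2$ such averages, we have to expand their logarithms with summable errors. See [21] for a determinantal approximation of permanents, and [7] for recent sharp asymptotics of Hamilton cycles in tournaments.

### 1.1. Main results

Throughout, $n$ is odd and large, and
$$N=n-1,\qquad k=2\lfloor n^{1/1000}\rfloor .$$
All degrees $d$ are even, also in sums and products, and $p=d/N$. Constants $c,C>0$ may depend on fixed graphs and fixed integers, but not on $n$ or $d$. A quantity is *negligible* if it is $O(n^{-a})$ for every $a$.

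Let $\mathcal G_d$ be the set of $d$-regular graphs on $[n]$, let $g_d=|\mathcal G_d|$, and let $\pi_d$ be the uniform law on $\mathcal G_d$. Let $h(G)$ be the number of *oriented* Hamilton cycles of $G$. Let $F(G)$ be the number of *sequences* of oriented Hamilton cycles that partition its edges. Thus $F(K_n)=2^m m!\,\mathrm{HD}_n$. Choose such a sequence for $K_n$ uniformly, and let $\mu_d$ be the law of the union of its first $d/2$ cycles.

**Enumeration.**

**Theorem 1.** *Formula (1) holds as $n=2m+1\to\infty$.*

**Corollary 2.** *The total variation distance between $\mu_d$ and $\pi_d$ tends to zero, uniformly for $k\le d\le N-k$.*

**Chaos decomposition.** For $G\in\mathcal G_d$ with adjacency matrix $A$, put
$$X=A-p(J-I),\qquad W=X/d,$$
where $J$ is the all-ones matrix. These matrices are symmetric, with zero diagonal and zero row sums. Call $G$ *expanding* if the operator norm satisfies $\|W\|\le d^{-2/5}$. The analogue of the normalized permanent in [11] is
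$$
D(G):=\frac{h(G)}{N!\,p^n}=\frac1{N!}\sum_{\sigma\text{ an }n\text{-cycle}}\ \prod_{i=1}^n(1+NW_{i\sigma(i)}).\tag{2}
$$
For $r<n$, let $\ell_r$ be the sum of $\prod W_{ij}$ over all sets of $r$ arcs $(i,j)$ that form vertex-disjoint directed paths. Define the *cumulants* $c_j=c_j(G)$ by the formal identity
$$Z(t):=\sum_{r<n}\ell_rt^r=\exp\Big(\sum_{j\ge1}c_jt^j\Big).$$
Let $\tau$ be a random variable such that $N/\tau$ has the Gamma$(n,1)$ law.

**Theorem 3.** *There is an absolute constant $j_0$ such that, for all $d\ge k$ and all expanding $G\in\mathcal G_d$,*
$$
\log D(G)=\Psi(c_1,\dots,c_{j_0})+O(n^{-3}),\qquad \Psi(c):=\log\mathbb E\Big[e^{\sum_{j\le j_0}c_j\tau^j};\ \tau\le2\Big].
$$

**Second moment.** Degrees below $k$ are handled together. Put $\bar F=\mathbb E_{\pi_k}F$.

**Theorem 4.** $\mathbb E_{\pi_k}F^2=(1+o(1))\bar F^2$.

### 1.2. Outline of the paper

Section 2 derives Theorem 1 and Corollary 2 from Theorem 4 and two estimates for $h$. Section 3 proves Theorem 3. Section 4 bounds the fluctuations of the cumulants and deduces the two estimates. Section 5 proves Theorem 4.

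## 2. Enumeration and Contiguity

We use the enumeration of regular graphs, due to McKay, Wormald and Liebenau [19, 22, 24].

**Fact 1.** *Uniformly for $2\le d\le N-2$,*
$$g_d\sim\sqrt2\,e^{1/4}\big(p^p(1-p)^{1-p}\big)^{\binom n2}\binom Nd^n .$$
*Moreover, $g_k\sim(nk-1)!!\,(k!)^{-n}e^{-(k^2-1)/4}$.*

Define
$$\bar h_d=\mathbb E_{\pi_d}h,\qquad \tilde h_d=N!\,p^n\exp\Big(\frac{p^{-2}-1}{6n}\Big).$$

**Proposition 5.**

(a) *For $k<d\le N-k$, we have $\mathbb E_{\pi_d}|h/\bar h_d-1|=O(d^{-3/2})$.*

(b) *For $N/3\le d\le N-k$, we have $\bar h_d=(1+O(n^{-6/5}))\tilde h_d$.*

(c) *For $d>N-k$, every $G\in\mathcal G_d$ satisfies $h(G)=(1+O(n^{-6/5}))\tilde h_d$.*

**Proposition 6.** *For $k<d\le N-k$, we have $\mathbb E_{\mu_d}\log h\le\log\bar h_d+O(d^{-6/5})$.*

Both are proved in Section 4. The proof of Proposition 6 uses Lemma 7 and Proposition 8 below, which do not depend on it.

The number $g_k\bar F$ counts sequences of $k/2$ edge-disjoint oriented Hamilton cycles. Choosing them one at a time, Proposition 5(c) gives
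$$
g_k\bar F\sim\prod_{N-k<d\le N}\tilde h_d\sim (N!)^{k/2}e^{-k(k-2)/4}.\tag{3}
$$
We will show that $F(K_n)$ is asymptotic to
$$\Lambda:=g_k\bar F^2\prod_{k<d\le N-k}\bar h_d .$$

**Lemma 7.** $\Lambda\sim e^{-5/12}\,2^m(N!)^m(m!/m^m)^n$.

*Proof.* Count the pairs consisting of a graph in $\mathcal G_{d-2}$ and an oriented Hamilton cycle of its complement. This gives $g_d\bar h_d=g_{d-2}\bar h_{N-d+2}$. Let $b=\lfloor m/2\rfloor$ and apply this identity for $k<d\le2b$. By (3) and Proposition 5(b),
$$
\Lambda\sim\frac1{g_{2b}}\prod_{2b<d\le N}\tilde h_d\prod_{N-2b<d\le N}\tilde h_d
\sim\frac{e^{1/12}}{g_{2b}}\,(N!)^m\Big(\frac{m!}{m^m}\Big)^n\binom mb^n .
$$
Here each product contributes $\frac1{12}\int_{1/2}^1(p^{-2}-1)\,dp=\frac1{24}$ to the exponent. For $p=b/m$, Stirling's formula gives
$$
\binom mb\Big/\binom{2m}{2b}=\sqrt2\,\big(p^p(1-p)^{1-p}\big)^{m}\exp\Big(-\frac1{8m}+O(m^{-2})\Big).
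$$
Hence $\binom mb^n/g_{2b}\sim2^me^{-1/2}$ by Fact 1. ∎

**Proposition 8.** $F(K_n)\ge(1-o(1))\Lambda$.

*Proof.* Sample $G_{N-k}$ from $\pi_{N-k}$. For $d=N-k,\dots,k+2$, obtain $G_{d-2}$ by deleting a uniform oriented Hamilton cycle from $G_d$. Finally, choose uniform ordered oriented decompositions of $G_k$ and of the complement $G_{N-k}^c$. Put
$$\mathcal W=g_k\,F(G_{N-k}^c)\,F(G_k)\prod_{k<d\le N-k}h(G_d),$$
with $\mathcal W=0$ if some step is impossible. Each sequence counted by $F(K_n)$ is produced with probability $1/\mathcal W$. Therefore $F(K_n)=\mathbb E\mathcal W$.

Let $\pi_d^*$ be the law with likelihood ratio $h/\bar h_d$ with respect to $\pi_d$. A deletion step sends $\pi_d^*$ to the law of the complement of a sample from $\pi^*_{N-d+2}$. By Proposition 5(a), it sends $\pi_d$ to within total variation distance $O(d^{-3/2}+(N-d+2)^{-3/2})$ of $\pi_{d-2}$. These errors sum to $o(1)$.

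Correcting each step by a maximal coupling, we obtain graphs $\tilde G_d$ with laws $\pi_d$ that, with probability $1-o(1)$, equal $G_d$ for all $d$. Proposition 5(a) gives $\mathbb E\sum_d|h(\tilde G_d)/\bar h_d-1|=o(1)$. Theorem 4 and Chebyshev's inequality handle the two factors $F$. Thus
$$\mathcal W/\Lambda\to1\quad\text{in probability},\tag{4}$$
which proves the claim. ∎

*Proof of Theorem 1.* Take a uniform sequence counted by $F(K_n)$, and now let $G_d$ be the union of its first $d/2$ cycles. Reveal $G_{N-k}^c$, then its decomposition, then the middle cycles in reverse order, and then the decomposition of $G_k$. Both $G_k$ and $G_{N-k}^c$ have law $\mu_k$. The chain rule for Shannon entropy gives
$$
\log F(K_n)\le \sum_G\mu_k(G)\log\frac{F(G)^2}{\mu_k(G)}+\sum_{k<d\le N-k}\mathbb E_{\mu_d}\log h .
$$
By Jensen's inequality the first sum is at most $\log\sum_{G\in\mathcal G_k}F(G)^2$. Theorem 4 and Proposition 6 therefore give $\log F(K_n)\le\log\Lambda+o(1)$. Combine this with Proposition 8 and Lemma 7, and divide by $2^mm!$. ∎

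*Proof of Corollary 2.* The distance between the uniform law and the output of the procedure in Proposition 8 is $\mathbb E(1-\mathcal W/F(K_n))_+$. It tends to zero by (4) and Theorem 1. The coupling with $(\tilde G_d)$ finishes the proof. ∎

## 3. Chaos Decomposition and Cumulant Bounds

In this section $G$ is expanding and $d\ge k$. Thus $\|W\|\le s:=n^{-1/2500}$. Put $r_0=\lfloor n\sqrt s\rfloor$.

### 3.1. The decomposition

A system of directed paths with $r<n$ arcs lies in $(N-r)!$ oriented Hamilton cycles of $K_n$. Also $\mathbb E\tau^r=N^r(N-r)!/N!$. Expanding (2) therefore gives
$$
D(G)=\sum_{r<n}\ell_r\,\mathbb E\tau^r+\frac{N^n}{N!}\,\ell_n,\tag{5}
$$
where $\ell_n$ is the sum of $\prod W_{ij}$ over oriented Hamilton cycles. This is the counterpart of the Hoeffding decomposition in [11]. Gamma integrals play a similar role in [10].

**Lemma 9.** $|\ell_r|\le\binom nr(2s)^r$ *for $0\le r\le n$.*

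*Proof.* For a matrix $M$ of order $n'$, let $\mathrm{per}_r(M)$ be the sum of its $r\times r$ subpermanents. It equals $\langle\phi,M^{\otimes r}\phi\rangle/r!$, where $\phi$ is the indicator of tuples with distinct entries. So $|\mathrm{per}_r(M)|\le\binom{n'}r\|M\|^r$.

Arcs with distinct heads and distinct tails form paths and cycles. Inclusion–exclusion over the cycles gives, for $r<n$,
$$\ell_r=\sum_{U\subset[n],\,|U|\le r}\det(-W_U)\,\mathrm{per}_{r-|U|}(W_{U^c}),$$
where subscripts denote principal submatrices. For $r=n$ the same holds with the restriction $1\notin U$. Now use $|\det W_U|\le s^{|U|}$. ∎

### 3.2. Gaussian representation

We use the zero-component device of de Gennes [6]. Attach variables $x_v\in\mathbb R$ and $y_v\in\mathbb R^q$ to each vertex. Let $\langle\cdot\rangle_{M,M'}$ be the formal Gaussian expectation, defined by Wick pairings, in which $x$ has covariance $M$ and the $q$ components of $y$ independently have covariance $M'$. Put
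$$f(x,y)=1+\sqrt2\,x+\tfrac12(x^2+|y|^2).$$
In $\langle\prod_vf(x_v,y_v)\rangle_{tW,tW}$ the pairings form disjoint paths and cycles. Each path has weight $2$, and each cycle has a weight divisible by $1+q$. The expression is a polynomial in $q$, and its value at $q=-1$ is $Z(t)$. We evaluate all expressions below at $q=-1$. This means that each closed loop of $y$-pairings has weight $-1$.

The homogeneous parts of $\log f$ of degrees one to four are $\sqrt2\,x$ and
$$
u_2=\frac{|y|^2-x^2}2,\qquad u_3=\sqrt2\Big(\frac{x^3}6-\frac{x|y|^2}2\Big),\qquad u_4=-\frac{x^4}8+\frac{3x^2|y|^2}4-\frac{|y|^4}8 .
$$
The linear part can be dropped because $W\mathbf 1=0$. The logarithm of a Wick expansion is the sum of its connected terms. Consequently
$$
c_j=\sum_\Gamma a_\Gamma\hom(\Gamma),\qquad \hom(\Gamma):=\sum_{\varphi:V(\Gamma)\to[n]}\ \prod_{uv\in E(\Gamma)}W_{\varphi(u)\varphi(v)}.\tag{6}
$$
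Here $\Gamma$ runs over connected loopless multigraphs with $j$ edges and minimum degree at least two, and the $a_\Gamma$ are absolute constants.

The absolute row sums of $W$ are at most $2$, and its entries are at most $s$ in absolute value. Each $\Gamma$ has an edge outside a spanning tree, so
$$c_j=O(ns)\quad\text{for each fixed }j.\tag{7}$$

To treat large $j$, write $f=e^{\sqrt2x+u_2}g$, so that $g-1$ has only terms of degree at least three. Absorbing $u_2$ into the covariances gives
$$
Z(t)=\Big(\frac{\det(I-tW)}{\det(I+tW)}\Big)^{1/2}\Big\langle\prod_vg(x_v,y_v)\Big\rangle_{C^+,C^-},\qquad C^\pm=tW(I\pm tW)^{-1}.\tag{8}
$$
The absorption formula, with prefactor $\det(I+tW)^{-1/2}\det(I-tW)^{-q/2}$, is ordinary Gaussian integration for positive semidefinite matrices and positive integers $q$. Each coefficient in $t$ is a polynomial in $q$ and the matrix entries. So it holds in general as an identity of formal series.

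We use the following case of the Kotecký–Preiss theorem [16].

**Fact 2.** *Suppose that complex weights $\zeta(U)$ on nonempty subsets of $[n]$ satisfy $\sum_{U\ni v}|\zeta(U)|e^{|U|}\le1$ for all $v$. Then the sum of $\prod\zeta(U)$ over families of disjoint sets is nonzero. Its logarithm, continued analytically from $\zeta=0$, has modulus at most $n$.*

**Lemma 10.** *Let $R=s^{-10^{-6}}$. Then $|c_j|\le2nR^{-j}$ for all $j\le r_0$.*

*Proof.* *Step 1. A majorant.* For $|t|\le R$, both $C^\pm$ are bounded entrywise by $K=\sum_{j\ge1}R^j|W^j|$, where absolute values are taken entrywise. The terms with $j>10^4$ contribute at most $n^{-2}$ to each entry.

The matrix $W+J/N$ is nonnegative, and hence so is its $j$th power $W^j+(n/N)^jJ/n$. For $j\le10^4$ this gives $|W^j|\le W^j+3J/n$. It follows that the row sums of $K$ are $O(s^{-1/100})$, and that
$$\|K_U\|\le Cs^{-1/100}(s+|U|/n)\le s^{2/5}\qquad\text{if }|U|\le r_0 .$$

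*Step 2. Connected terms.* Split each pairing in (8) into connected components. The last factor of (8) then has the form in Fact 2. The weight $\zeta(U)$ sums over choices of a nonconstant term $x^i|y|^{2j}$ of $g$ at each vertex of $U$, and over connected pairings.

Consider the absolute coefficients of these terms with $i+2j=r$. Their sum is at most the coefficient of $z^r$ in $(1+\sqrt2z+z^2)e^{\sqrt2z+z^2}$, which is at most $C^r/\sqrt{r!}$. Therefore
$$
|\zeta(U)|\le\sum_\Gamma\ \prod_{v\in U}C^{\deg v}\sqrt{(\deg v)!}\ \prod_e\frac{K_e^{m_e}}{m_e!}.
$$
The sum is over connected multigraphs on $U$ of minimum degree at least three, with loops allowed and edge multiplicities $m_e$.

*Step 3. Summation.* Let $u=|U|\le r_0$. Split $\Gamma$ into a spanning tree with degrees $t_v$ and a remainder with degrees $r_v$. The remainder has $e'\ge u/2$ edges, and $(t_v+r_v)!\le2^{t_v+r_v}t_v!\,r_v!$.

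Let $z_v\ge0$ be independent, with $z_v^2$ standard exponential. Then $\sqrt{r!}\le2^{r/2}\mathbb Ez_v^r$. So the remainders with $e'$ edges contribute at most
$$
C^{e'}\,\mathbb E\frac{(z^\top K_Uz)^{e'}}{e'!}\le(2Cs^{2/5})^{e'}\,\mathbb Ee^{|z|^2/2}=(2Cs^{2/5})^{e'}2^u .
$$
The sum over $e'\ge u/2$ is at most $(Cs^{1/5})^u$.

For $u\ge2$ there are $(u-2)!/\prod(t_v-1)!$ labelled trees with given degrees. There are at most $4^u$ degree sequences, and $\prod t_v\le2^u$. Place one vertex at $v$ and sum the others using the row sums of $K$. Each set $U$ arises $(u-1)!$ times. Hence the trees on all sets $U\ni v$ of size $u$ contribute at most $(Cs^{-1/100})^u$. We obtain
$$\sum_{U\ni v,\ |U|\le r_0}|\zeta(U)|e^{|U|}\le\sum_{u\ge1}(Cs^{19/100})^u=o(1).$$

Since $t^{|U|}$ divides $\zeta(U)$, discarding the sets with $|U|>r_0$ does not change $c_1,\dots,c_{r_0}$. After this change the logarithm of (8) is analytic for $|t|\le R$, with modulus at most $2n$. Cauchy's estimate finishes the proof. ∎

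*Proof of Theorem 3.* By Lemma 10 we can fix $j_0\ge4$ with $\sum_{j_0<j\le r_0}4^j|c_j|=O(n^{-3})$. Put $\tilde Z(t)=\exp(\sum_{j\le r_0}c_jt^j)$. By (7), its exponent is $O(ns)$ for $|t|\le4$. Its Taylor polynomial of degree $r_0$ is $\sum_{r\le r_0}\ell_rt^r$. So the two differ by at most $e^{O(ns)}2^{-r_0}$ on $[0,2]$.

By Lemma 9, the terms of (5) with $r>r_0$ total at most $n\sum_{r>r_0}(2esn/r)^r\le e^{-r_0}$. Moreover,
$$\sum_{r\le r_0}|\ell_r|\,\mathbb E[\tau^r;\tau>2]\le e^{2sn}\big(\mathbb E\tau^{2r_0}\big)^{1/2}\,\mathbb P(\tau>2)^{1/2}\le e^{-cn}.$$
Thus $D(G)=\mathbb E[\tilde Z(\tau);\tau\le2]+O(e^{-r_0/2})$. The main term is at least $e^{-O(ns)}$, and $ns=o(r_0)$. Take logarithms and drop the cumulants beyond $j_0$. ∎

### 3.3. Dense graphs

**Lemma 11.** *If $d\ge N/3$ and $G$ is expanding, then $\log(h(G)/\tilde h_d)=O(|\operatorname{tr}W^3|+n^{-6/5})$.*

*Proof.* The entries of $W$ are $O(1/n)$. Consider a multigraph in (6) with $v$ vertices and $e$ edges.

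- If $v=e$, it is a cycle. The cycles sum to the logarithm of the determinantal factor in (8), which is $-\sum_{j\text{ odd}}t^j\operatorname{tr}W^j/j$. Here $\operatorname{tr}W=0$, and $\operatorname{tr}W^j=O(\|W\|^3)=O(n^{-6/5})$ for $j\ge5$.
- If $v\le e-2$, it contributes $O(n^{-2})$.
- If $v=e-1$ and some edge has multiplicity one, sum over the ends of that edge first. This gives $O(\|W\|/n)$.

In the remaining case $v+1=e\ge2(v-1)$. The multigraph is then a triple edge or a path of two double edges. Their contributions to $c_3$ and $c_4$ are
$$
\tfrac12\,u_3(\partial)u_3\sum_{i,j}W_{ij}^3\qquad\text{and}\qquad\tfrac12\,u_2(\partial)^2u_4\sum_i\Big(\sum_jW_{ij}^2\Big)^2 .
$$
Using $\Delta|y|^2=2q$ and $\Delta^2|y|^4=8q(q+2)$, we find
$$u_3(\partial)u_3=\tfrac13+q=-\tfrac23,\qquad u_2(\partial)^2u_4=-\tfrac14(3+8q+q^2)=1 .$$
Put $a=(1-p)/p$. The two sums over entries equal $a(a-1)/n$ and $a^2/n$, up to $O(n^{-2})$. The two contributions therefore total $(a^2+2a)/(6n)=(p^{-2}-1)/(6n)$, up to the same error.

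Finally, $\mathbb E|\tau-1|=O(n^{-1/2})$ gives $\Psi(c)=\sum c_j+O(n^{-1/2}\sum|c_j|+n^{-3})$. Apply Theorem 3. ∎

## 4. Analysis of the Cumulants

### 4.1. Reduction to cores

For a loopless multigraph $\Gamma$, let $\operatorname{inj}(\Gamma)$ be the sum in (6) restricted to injective maps. Put $Y_\Gamma=n^{1-\operatorname{comp}(\Gamma)}\operatorname{inj}(\Gamma)$, where $\operatorname{comp}$ counts components. A *core* is a nonempty simple graph of minimum degree at least two.

**Lemma 12.** *There are a fixed finite family $\mathcal H$ of cores, containing the triangle, and numbers $z_d=O(n\log n)$ with the following property. For all $d\ge k$ and all expanding $G\in\mathcal G_d$,*
$$|\log h(G)-z_d|\le C(Y+n^{-3}),\qquad Y:=\sum_{H\in\mathcal H}|Y_H| .$$

*Proof.* For connected $\Gamma$, the sum $\hom(\Gamma)$ is a sum of terms $Y_{\Gamma'}$ over loopless quotients. Apply the following reductions.

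- At a multiple edge, use $W_e^2=\frac{1-2p}dW_e+\frac{p(1-p)}{d^2}$. The constant term may create a new component, but it is at most $1/n$.
- At a vertex of degree one, use the zero row sums. They replace $\operatorname{inj}(\Gamma)$ by minus the sum over identifications of that vertex with another one. No new component appears.
- Delete an isolated vertex. This produces a factor $1-O(1/n)$.

Each reduction has bounded coefficients in the normalization $Y_\Gamma$, and decreases the number of vertices plus edges. The process ends with cores and the empty graph, for which $Y_\emptyset=n$. Hence $c_j=b_j+O(Y)$ for $j\le j_0$, where $b_j=O(n)$ depends only on $n$ and $d$. Since $\Psi$ is $2^{j_0}$-Lipschitz in each coordinate, we may take $z_d=\log(N!p^n)+\Psi(b)$. ∎

### 4.2. Moment bounds under the uniform measure

For $k\le d\le N/2$ and an edge set $S$ of fixed size,
$$\pi_d(S\subset G)\le Cp^{|S|}.\tag{9}$$
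The same bound holds conditionally on $G$ avoiding a given Hamilton cycle. To see this, we may assume $p\le1/10$. Given $G\supset S$ and $ab\in S$, there are at least $nd/2$ admissible switchings $ab,a'b'\to ab',a'b$ that retain $S\setminus\{ab\}$. Each resulting graph arises at most $d^2$ times. Induction on $|S|$ gives (9).

Write $X_S=\prod_{e\in S}X_e$. The next lemma uses switchings as an integration by parts, as in [2]; see [26] for related bounds in dense graphs.

**Lemma 13.** *For $k\le d\le N-k$ and $|S|=r$ fixed, $|\mathbb E_{\pi_d}X_S|\le C(\sqrt d/n)^r$.*

*Proof.* By complementation, assume $p\le1/2$. Put $\chi=X/\sqrt{p(1-p)}$ and $a_r=\max_{|S|=r}|\mathbb E\chi_S|$, with $a_r=0$ for $r<0$. By (9), $a_r\le Cp^{r/2}$. We must show that $a_r=O(n^{-r/2})$.

*Step 1. Leaves.* Suppose that $S$ has a vertex of degree one. Average its position over all positions not occupied by the other vertices, and use the zero row sums. Since $\chi_e^2=1+(1-2p)\chi_e/\sqrt{p(1-p)}$, we get
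$$|\mathbb E\chi_S|\le Cn^{-1}(a_r+p^{-1/2}a_{r-1}+a_{r-2}).\tag{10}$$

*Step 2. Subdivision.* Let $ab\in S$, and let $a',b'$ be new vertices. The switching above is a bijection, so $\chi_{S\setminus\{ab\}}$ is orthogonal to
$$A_{ab}A_{a'b'}(1-A_{ab'})(1-A_{a'b})-(1-A_{ab})(1-A_{a'b'})A_{ab'}A_{a'b}.$$
Put $(x_1,x_2,y_1,y_2)=(\chi_{ab},\chi_{a'b'},\chi_{ab'},\chi_{a'b})$. Divided by $(p(1-p))^{3/2}$, this difference equals
$$x_1+x_2-y_1-y_2+\frac{1-2p}{\sqrt{p(1-p)}}(x_1x_2-y_1y_2)+y_1y_2(x_1+x_2)-x_1x_2(y_1+y_2).$$
The term $x_1$ gives $S$. The term $y_1x_2y_2$ gives the graph $S^+$ in which $ab$ is subdivided twice. All other terms give graphs with a leaf. By (10),
$$
|\mathbb E\chi_S+\mathbb E\chi_{S^+}|\le C\Big(n^{-1}a_{r-2}+n^{-1/2}a_{r-1}+d^{-1}\max_{r\le r'\le r+2}a_{r'}\Big).\tag{11}
$$

*Step 3. Long paths.* Let $S'$ be obtained by subdividing $ab$ exactly $2T$ times, with $T$ fixed. We claim that
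$$\mathbb E\chi_{S'}=O(n^{r+1-T/10}).\tag{12}$$
For $d\le n^{0.9}$ this follows from $a_{r+2T}\le Cp^T$.

Let $d>n^{0.9}$. By Fact 1, the binomial random graph of density $p$ is $d$-regular with probability $e^{-O(n\log n)}$. Apply Hoeffding's inequality and a union bound over sign vectors. With $\pi_d$-probability at least $1-e^{-n}$, we get $|u^\top Xw|\le n^{1.6}$ for all $u,w\in[-1,1]^n$.

Choose an induced matching of $\lfloor T/2\rfloor$ edges inside the new path. Average their ends over disjoint vertex sets of size $cn$, keeping the other vertices fixed. The average factorizes, and each chosen edge gives $O(n^{-0.4})$. Passing from $X$ to $\chi$ costs $O(n^{(r+2T)/20})$. This proves (12).

*Step 4. Induction.* We show by induction on $j$ that $a_r=O(n^{-j/2})$ for every fixed $r\ge j$. This is known for $j\le0$. For $j\ge1$, apply (11) successively $T$ times and then (12), with $T$ large. The cases $j-1$ and $j-2$ give
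$$a_r\le Cn^{-j/2}+Cd^{-1}\max_{r\le r'\le r+2T}a_{r'} .$$
Iterate this $500j$ times, and use $d\ge n^{1/1000}$ and $a_{r'}=O(1)$. ∎

Every power $X_e^j$ with $j\ge2$ equals $\alpha X_e+\beta$, where $|\alpha|\le1$ and $|\beta|\le p$. By Lemma 13, a product of $e$ entries of $X$ supported on $e^*$ distinct pairs therefore has expectation $O(d^{e/2}n^{-e^*})$. A union of cores has at most $e^*$ vertices, and a closed walk has at most $e^*+1$. Summing over their shapes gives, for each fixed $j$ and $k\le d\le N-k$,
$$
\mathbb E_{\pi_d}Y^{2j}=O(d^{-3j}),\qquad\mathbb E_{\pi_d}\operatorname{tr}W^{2j}=O(nd^{-j}).\tag{13}
$$
In particular, the event $\{Y\le\frac12,\ \|X\|\le d^{0.55}\}$ has negligible complement.

*Proof of Proposition 5.* If $d>N-k$, then $\|W\|$ and $\operatorname{tr}W^2$ are both $O(k/n)$. So (c) follows from Lemma 11.

Now let $k<d\le N-k$, and let $\mathcal E$ be the event that $G$ is expanding and $Y\le1$. Lemma 12 and (13) give
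$$\mathbb E_{\pi_d}\big[|he^{-z_d}-1|;\mathcal E\big]=O(d^{-3/2}).$$
Some expanding graph has $Y=O(d^{-3/2})$, and $|\operatorname{tr}W^3|\le Y$. For $d\ge N/3$, Lemma 11 therefore gives $z_d=\log\tilde h_d+O(n^{-6/5})$. Both (a) and (b) will follow once we show that
$$\pi_d^*(\mathcal E^c)=O(d^{-2}).\tag{14}$$

Brégman's theorem [4] implies that a $0$–$1$ matrix of order $n'$ with row sums at most $d$ has permanent at most $(d!)^{n'/d}$. For $d\ge N/3$ it gives $h\le n^{O(1)}\tilde h_d\le n^{O(1)}\bar h_d$. Negligible events under $\pi_d$ are then negligible under $\pi_d^*$, which proves (14) in this range.

Let $d<N/3$. A sample from $\pi_d^*$ is $G'\cup M$, where $(G',M)$ is a uniform edge-disjoint pair of a graph in $\mathcal G_{d-2}$ and a Hamilton cycle. Write $X=X'+X''$ for the sum of their centered adjacency matrices, so that $\|X''\|\le4$. By the dense case, the law of $G'$ has density $n^{O(1)}$ with respect to $\pi_{d-2}$. Outside a negligible event, $G'\cup M$ is therefore expanding and $Y(G')\le\frac12$.

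It remains to bound the terms of $\operatorname{inj}(H)$ containing a factor $X''$. The cycle $M$ is uniform, so the conditional form of (9) gives
$$\mathbb E|X''_{S_1}X'_{S_2}|\le Cn^{-|S_1|}p^{|S_2|}$$
for disjoint $S_1,S_2$. Let $H$ have $e$ edges, and square the sum of these terms. Each union of two copies of $H$ has no more vertices than edges, and at most $2e-2$ of its edges carry no factor $X''$. The second moment is thus $O(d^{2e-2}/d^{2e})=O(d^{-2})$. Markov's inequality proves (14). ∎

### 4.3. Moment bounds in a random decomposition

Take a uniform sequence counted by $F(K_n)$, and give its $i$th cycle colour $i$. For a fixed graph $H$ and a map $\kappa:E(H)\to[m]$, let $\nu_H(\kappa)$ count the injective embeddings of $H$ with these edge colours.

**Lemma 14.** *For a fixed cycle $\Gamma$, we have $\mathbb E\,\nu_\Gamma(\kappa)^2=O(\log^8n)$, uniformly in $\kappa$.*

*Proof.* We start with a comparison of the kind used in [23]. Let $S$ be a set of coloured edges using at most $m/2$ colours. Choose the cycles one at a time, starting with these colours. Suppose that the remaining degree is $d$ and the next colour has $t$ prescribed edges. Brégman's bound allows at most $2^t(d!)^{(n-t)/d}\le(2e/d)^t(d!)^{n/d}$ choices. On the other hand, Lemma 7 and Proposition 8 give $F(K_n)\ge e^{-O(n\log n)}\prod_d(d/e)^n$. Therefore
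$$\mathbb P(S\text{ occurs})\le e^{O(n\log^2n)}(C/n)^{|S|}.\tag{15}$$

Fix the partition of $E(\Gamma)$ into $j$ colour classes. We may assume $j\ge2$, since no short cycle is monochromatic. Each colour has degree two. So the position of one vertex determines a copy up to $O(1)$ choices, and $\nu_\Gamma\le Cn$.

Let $\log^4n\le T\le Cn$ and $t=\lceil n\log^3n/T\rceil$. Call $\kappa$ *heavy* if $\nu_\Gamma(\kappa)\ge T$. Suppose that more than $jt$ colours occur in heavy colourings. We can then choose heavy $\kappa_1,\dots,\kappa_t$, each using a colour absent from its predecessors. For each we can choose $T'=\lceil cT\rceil$ vertex-disjoint copies. Listed in order, every copy has a coloured edge not seen before.

We sum (15) over such lists. If the next copy has $f\ge1$ new edges, its old edges form $f$ paths, possibly trivial. Each path has $O(n)$ placements among the earlier coloured edges. So the sum of $(C/n)^f$ over possible next copies is $O(1)$. The copies of each $\kappa_i$ can be listed in $T'!$ orders. Hence a list exists with probability at most
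$$e^{O(n\log^2n)}\big(n^jC^{T'}/T'!\big)^t\le e^{O(n\log^2n)-tT}\le e^{-n}.$$
By symmetry of the colours, $\mathbb P(\nu_\Gamma(\kappa)\ge T)\le(jt/m)^j+e^{-n}=O(T^{-2}\log^6n)$. Summing over $T$ proves the lemma. ∎

*Proof of Proposition 6.* Let $A_i$ be the adjacency matrix of colour $i$. Let $\xi_1,\dots,\xi_m$ be independent Bernoulli$(p)$ variables, independent of the decomposition. The colours are exchangeable. So under $\mu_d$ the matrix $X$ has the law of $\sum_i(\xi_i-p)A_i$ conditioned on $\sum_i\xi_i=d/2$. This event has probability at least $c/\sqrt d$. We first work without conditioning.

Expansion follows as in the Alon–Roichman theorem [1]. The matrix Bernstein inequality [27] states that independent centered symmetric $n\times n$ matrices $B_i$ with $\|B_i\|\le b$ and $\|\sum\mathbb EB_i^2\|\le v$ satisfy
$$\mathbb P\Big(\Big\|\sum B_i\Big\|\ge x\Big)\le2n\exp\Big(-\frac{x^2}{2v+2bx/3}\Big).$$
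Take $b=2$, $v=2d$ and $x=d^{3/5}$. The probability of not expanding is then negligible, also after conditioning.

Let $H$ be a core with $e$ edges, and let $\Gamma$ be a cycle in it. Then $\nu_H(\kappa)\le Cn^{\operatorname{comp}(H)-1}\nu_\Gamma(\kappa|_\Gamma)$, and
$$Y_H=d^{-e}n^{1-\operatorname{comp}(H)}\sum_\kappa\nu_H(\kappa)\prod_{f\in E(H)}(\xi_{\kappa(f)}-p).$$
Group the colourings by their partition into colour classes. Replace each higher power of $\xi_i-p$ by $\alpha(\xi_i-p)+\beta$, where $|\alpha|\le1$ and $|\beta|\le p$. In each resulting sum, $t$ classes carry a constant and $u$ classes carry a centered variable, with $2t+u\le e$.

Use the triangle inequality over the colours of the $t$ classes, and orthogonality over the others. By Lemma 14 the $L^2$ norm of this part of $Y_H$ is
$$O\big(d^{-e}(mp)^{t+u/2}\log^4n\big)=O(d^{-3/2}\log^4n).$$
Conditioning multiplies the norm by $O(d^{1/4})$, so $\mathbb E_{\mu_d}Y=O(d^{-6/5})$.

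Use Lemma 12 on expanding graphs and $\log h\le n\log n$ on the others. Since $z_d=\log\bar h_d+O(d^{-3/2})$ by the proof of Proposition 5, the result follows. ∎

## 5. Analysis of the Second Moment

Let $\mathcal L=[k/2]\times\{+,-\}$, and let a bar reverse the sign. An ordered oriented decomposition of $G\in\mathcal G_k$ labels each half-edge by $(i,+)$ or $(i,-)$, according as the $i$th cycle leaves or enters through it. Two decompositions give each half-edge a *type* $(a,b)\in\mathcal L^2$. The types at a vertex $v$ form a permutation $\sigma_v$ of $\mathcal L$. Put $\rho_{ab}=\#\{v:\sigma_v(a)=b\}$. Edges join type $(a,b)$ to type $(\bar a,\bar b)$, so $\rho$ is *symmetric* in the sense that $\rho_{ab}=\rho_{\bar a\bar b}$.

Conversely, fix $\sigma=(\sigma_v)$ with symmetric $\rho$. A *pairing* chooses a bijection between the half-edges of the two types in each class $\{(a,b),(\bar a,\bar b)\}$. There are $(\prod\rho_{ab}!)^{1/2}$ pairings. Each gives a multigraph with $k$ *factors*, namely a first and a second factor for each index $i\le k/2$. Every factor is a spanning union of directed cycles. Let $q(\sigma)$ be the fraction of pairings for which the multigraph is simple and all factors are connected.

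Let the $\sigma_v$ be independent and uniform. Define
$$Q(\rho)=\frac{(n!)^{2k}}{(nk)!\prod\rho_{ab}!},\qquad w(\rho)=\mathbf 1\{\rho\text{ symmetric}\}\Big(\frac2{\pi nk}\Big)^{1/4}Q(\rho)^{-1/2}.$$
We have $\sum_GF(G)^2=\sum_\sigma q(\sigma)(\prod\rho_{ab}!)^{1/2}$, summed over $\sigma$ with symmetric $\rho$. Combine this with (3), Fact 1 and $(nk-1)!!/\sqrt{(nk)!}\sim(2/(\pi nk))^{1/4}$. The result is
$$
\frac{\mathbb E_{\pi_k}F^2}{\bar F^2}\sim n^ke^{k^2/4-k+1/4}\;\mathbb E[w(\rho)q(\sigma)].\tag{16}
$$

### 5.1. The overlap matrix

Put $x=\rho-(n/k)J$. It lies in the space $V$ of $k\times k$ matrices with zero row and column sums, which has dimension $\delta=(k-1)^2$. Call $\rho$ *central* if $|x|^2\le nk^3$ in the Euclidean norm.

**Lemma 15.** *We have $\mathbb E[w;\text{central}]\le e^{1/4}+o(1)$ and $\mathbb E[w;\text{not central}]\le e^{-k^3/20}$. Moreover, $w\le e^{k^4}$ on central matrices.*

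*Proof.* Let $P$ be the law of $\rho$.

*Step 1. The tail.* We use the inequality of Bristiel and Caputo [5] with exponent $3/2$. A nonnegative $k\times k$ matrix $B$ with rows $B_a$ satisfies
$$\operatorname{per}B\le\max\{1,\,k!/k^{2k/3}\}\prod_a\|B_a\|_{3/2}.$$
For $B_{ab}=(k\rho_{ab}/n)^{2/3}$ and large $k$, this says $\operatorname{per}B\le k!$. Since $P(\rho)\prod B_{ab}^{\rho_{ab}}\le(\operatorname{per}B/k!)^n$, we get $P(\rho)\le e^{-2E/3}$, where $E=\sum\rho_{ab}\log(k\rho_{ab}/n)$.

The usual lower bound for multinomial probabilities gives $Q(\rho)\ge(n+1)^{-k^2}e^{-E}$. Pinsker's inequality gives $E\ge|x|^2/(2n)$. The noncentral sum is therefore at most $(n+1)^{2k^2}e^{-k^3/12}$.

*Step 2. A local bound.* Let $\rho$ be central, and let $\Sigma$ be a uniform permutation matrix. Then $\operatorname{Var}\langle u,\Sigma\rangle=|u_V|^2/(k-1)$, where $u_V$ is the projection of $u$ on $V$. Tilt the law of $\Sigma$ by $e^{\langle\theta,\Sigma\rangle}$, with $\theta=(k-1)x/n$. Since $|\langle\theta,\Sigma\rangle|\le k^3/\sqrt n$, Taylor expansion gives
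$$P(\rho)=e^{-(k-1)|x|^2/(2n)+o(1)}P_\theta(\rho),$$
where $P_\theta$ is the law of a sum of $n$ tilted matrices.

Let $\phi_\theta$ be the characteristic function of one tilted matrix. We evaluate it at matrices $u$ with zero last row and column and other entries in $[-\pi,\pi]$. For an independent copy $\Sigma'$, we have $1-|\phi_\theta|^2=\mathbb E_\theta[1-\cos\langle u,\Sigma-\Sigma'\rangle]$. The tilt changes this by a factor $1+O(k^3/\sqrt n)$. Fourier inversion therefore gives
$$P_\theta(\rho)\le(2\pi)^{-\delta}\int e^{-n'(1-|\phi_0(u)|^2)/2}\,du,\qquad n'=n(1-O(k^3/\sqrt n)).$$

Number the labels $1,\dots,k$. Pair the permutations with $a\mapsto b,\ k\mapsto k$ with those obtained by exchanging these two images. This shows that $1-|\phi_0|^2\ge cu_{ab}^2/k^2$. So the region $\max|u_{ab}|>k^3/\sqrt n$ contributes at most $e^{-ck^4}$.

Elsewhere $1-|\phi_0|^2=|u_V|^2/(k-1)+O(k^{16}/n^2)$. The form $|u_V|^2$ has matrix $(I_{k-1}-J/k)^{\otimes2}$, with determinant $k^{-2(k-1)}$. Gaussian integration yields
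$$P(\rho)\le(1+o(1))\,k^{k-1}\Big(\frac{k-1}{2\pi n}\Big)^{\delta/2}e^{-(k-1)|x|^2/(2n)}.$$
Stirling's formula gives
$$Q(\rho)\sim k^{k-1}\Big(\frac k{2\pi n}\Big)^{\delta/2}e^{-k|x|^2/(2n)},$$
which also proves the bound on $w$.

*Step 3. Summation.* A symmetric integer matrix in $V$ consists of blocks $\left(\begin{smallmatrix}u&v\\v&u\end{smallmatrix}\right)$, each of squared norm $(u+v)^2+(u-v)^2$. The sums $u+v$ form an integer matrix of order $k/2$ with zero row and column sums. The differences are free, subject to parity. This lattice thus has dimension $(\delta+1)/2$ and covolume
$$(k/2)^{k/2-1}2^{k^2/4}=k^{k/2-1}2^{(\delta+3)/4}.$$
It has a fundamental cell of diameter $O(k^2)$. In the central region the exponents above vary by $o(1)$ on a cell, so
$$\sum_{\rho\text{ central, symmetric}}e^{-(k-2)|x|^2/(4n)}\le\frac{1+o(1)}{k^{k/2-1}2^{(\delta+3)/4}}\Big(\frac{4\pi n}{k-2}\Big)^{(\delta+1)/4}.$$
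Multiplying the prefactors, we obtain
$$\mathbb E[w;\text{central}]\le(1+o(1))\Big(\frac k{k-2}\Big)^{1/4}\Big(\frac{(k-1)^2}{k(k-2)}\Big)^{\delta/4}=e^{1/4}+o(1).\qquad∎$$

### 5.2. Reserved edges and parity

We will leave some edges unexposed and use them to close the factors, two at a time. This meets parity constraints, which we first arrange to average out.

Choose triples $I_1,\dots,I_{k/2}\subset[k/2]$ whose indicator vectors form a basis over $\mathbb F_2$. For example, take the four triples in $[4]$ and the triples $\{1,2,i\}$ with $i\ge5$. Identify each $I_j$ with $\mathbb Z_3$.

Fix $k/2$ disjoint lists, each of $\lfloor 2n/(3k)\rfloor$ disjoint ordered vertex triples. A triple $(v_0,v_1,v_2)$ in list $j$ is a *gadget* if each $\sigma_{v_z}$ fixes every label in $I_j\times\{+\}$, and one of the following holds for all $z,a\in\mathbb Z_3$:
$$\sigma_{v_z}(a,-)=(z+a,-),\qquad\text{or}\qquad\sigma_{v_z}(a,-)=(z-a,-).$$
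The same nine types occur in both cases. *Flipping* the gadget moves these nine half-edges, with any attached edges, from one arrangement to the other. This preserves $\rho$. We use only the first gadget in each list, and call its vertices *special*.

Call $\sigma$ *typical* if it has the following two properties.

- Every list contains a gadget.
- For $j=2,3$, any $j$ types with distinct first labels and distinct second labels occur together at $n(k-j)!/k!\pm n^{0.6}$ nonspecial vertices.

A triple is a gadget with probability at least $k^{-18}$. Together with Hoeffding's inequality, this shows that $\sigma$ is typical with probability at least $1-e^{-n^{0.1}}$. The flips split the typical $\sigma$ into orbits of size $2^{k/2}$.

Fix a typical $\sigma$ with symmetric $\rho$, and take a uniform pairing. Put $r=\lfloor n/k^4\rfloor$ and $L=k^5$. For each $i\le k/2$, form a set $R_i$ of $r$ vertices. It contains the special vertices of every list $j$ with $i\in I_j$. Fill it up with the first nonspecial vertices at which $\sigma_v$ fixes $(i,+)$ and exchanges $(i,-)$ with $(i+1,-)$, indices taken modulo $k/2$. These sets are constant on orbits. The half-edges of type $((i,+),(i,+))$ at $R_i$ are *reserved*.

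A *potential cycle* is a set of possible edges of the pairing that forms a cycle. It is an *obstacle* in either of two cases:

- It has length one or two, and contains no reserved half-edge and no special vertex.
- It has length between $3$ and $L$, lies in a factor of some index $i$, and avoids $R_i$.

Let $\mathcal O$ be the event that no obstacle occurs. Every pairing counted by $q(\sigma)$ lies in $\mathcal O$. The event does not depend on the edges at reserved half-edges. It is invariant under flips, because no obstacle uses a moved half-edge.

**Lemma 16.** *On each orbit, the average of $q(\sigma)$ is at most $(1+o(1))r^{-k}$ times the average of $\mathbb P(\mathcal O\mid\sigma)$, plus $e^{-\sqrt n}$.*

*Proof.* Expose all edges except those at reserved half-edges. For each $i$, this leaves $r$ free half-edges of type $((i,-),(i,-))$. From each of them, follow the first or the second factor of index $i$ until it reaches $R_i$. This defines two bijections $\alpha_i,\beta_i$ from the free half-edges to $R_i$. Put $\gamma_i=\alpha_i\beta_i^{-1}$.

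The missing edges are independent uniform bijections $M_i$ from $R_i$ to the free half-edges. For both factors to be connected, $\alpha_iM_i$ and $\beta_iM_i$ must be $r$-cycles. Boccara's formula [3] states that a permutation of $r$ points with cycle lengths $l_1,l_2,\dots$ is a product of two $r$-cycles in exactly
$$(r-1)!\int_0^1\prod_j\big((1-z)^{l_j}-(-z)^{l_j}\big)\,dz$$
ways. The substitution $z\mapsto1-z$ multiplies the integrand by the sign of the permutation. A factor with $l\ge2$ has modulus at most $((1-z)^2+z^2)^{l/2}\le e^{-lz(1-z)}$. If $\gamma_i$ has at most $2\sqrt n$ fixed points, the required probability for $M_i$ is therefore at most
$$(1+\operatorname{sgn}\gamma_i)\,r^{-2}\big(1+O(\sqrt n/r)\big).$$

To bound the fixed points, consider the half-edges of type $((i,-),(i+1,-))$ at the nonspecial vertices of $R_i$. Permute their partners uniformly. This preserves the law of the pairing, leaves $\beta_i$ unchanged, and composes $\alpha_i$ with a uniform permutation of those vertices. So $\gamma_i$ has more than $2\sqrt n$ fixed points with probability at most $1/\lfloor\sqrt n\rfloor!$. Consequently
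$$q(\sigma)\le(1+o(1))\,r^{-k}\,\mathbb E\Big[\mathbf 1_{\mathcal O}\prod_i(1+\operatorname{sgn}\gamma_i)\,\Big|\,\sigma\Big]+e^{-\sqrt n}.$$

Flipping gadget $j$ moves the half-edge of type $((a,-),(b,-))$ between $v_{b-a}$ and $v_{a+b}$. For $i\in I_j$, it composes $\alpha_i$ with a rotation of the three vertices and $\beta_i$ with a reflection. It thus changes $\operatorname{sgn}\gamma_i$ exactly for $i\in I_j$. Since the $I_j$ form a basis, the product averages to one on each orbit of pairs $(\sigma,\text{pairing})$. ∎

### 5.3. Avoiding short cycles

**Lemma 17.** *Uniformly over typical $\sigma$ with symmetric $\rho$,*
$$\mathbb P(\mathcal O\mid\sigma)\le(r/n)^k\exp\big(-k^2/4+k-\tfrac12+o(1)\big).$$

*Proof.* Let $\xi$ count the obstacles that occur, and let $\lambda=\mathbb E\xi$.

*Step 1. The mean.* Any $j\le L+2$ compatible edges occur with probability $(1+O(jn^{-1/3}))(k/n)^j$. Each of the $k^2/2$ classes has about $1/(k-1)$ loops on average. There are $k^2(k-1)^2/2$ pairs of types that can share a vertex. Each gives about $(k-1)^{-2}$ double edges, and each double edge is counted twice. Excluding reserved half-edges and special vertices changes these means by $O(k^3r/n)=o(1)$. So obstacles of length at most two contribute $(k+1)/2+k^2/4+o(1)$.

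Next consider the first factor of index $i$. Record the second labels of its successive outgoing half-edges. Up to relative errors $O(n^{-1/3})$, they have transition matrix
$$T_{bb'}=\frac{\mathbf 1\{b'\ne\bar b\}}{k-1}.$$
Avoiding $R_i$ subtracts $kr/n$ from the entry $((i+1,+),(i,+))$. Call the resulting matrix $T_*$. The expected number of obstacles of length $j\in[3,L]$ in this factor is $(1+O(jn^{-1/3}))\operatorname{tr}T_*^j/j$. The row sums of $T_*^3$ are at most $1-ck^{-4}$, so the terms with $j>L$ have negligible sum.

The matrix $T$ is doubly stochastic, and its other $k-1$ eigenvalues $\theta$ are $\pm1/(k-1)$. All cofactors of $I-T$ equal $k^{-1}\prod_\theta(1-\theta)$. Hence $\det(I-T_*)=(r/n)\prod_\theta(1-\theta)$, and
$$\sum_{j\ge3}\frac{\operatorname{tr}T_*^j}j=-\log\det(I-T_*)-\operatorname{tr}T_*-\tfrac12\operatorname{tr}T_*^2=\log\frac nr-\frac32+O(k^{-2}).$$
The same holds for second factors. A cycle lying in two factors uses a single class of edges, and such cycles of length at least three contribute $O(1/k)$. Altogether,
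$$\lambda=k\log(n/r)+k^2/4-k+\tfrac12+o(1).$$

*Step 2. Clean obstacles.* Let $\mathcal C$ consist of the potential cycles of length at most three, and those of length at most $L+2$ that lie in a factor. Each step along a factor hits a given vertex with probability at most $2k/n$. It follows that, for $j=0,1,2$, the members of $\mathcal C$ through $j$ given vertices have total probability at most $k^{14}n^{-j}$.

Let $t=\lceil n^{1/4}\rceil$. The probability that $t$ vertex-disjoint members of $\mathcal C$ occur is at most $2k^{14t}/t!\le e^{-t}$. Outside this event, a maximal disjoint family shows that at most $n^{1/3}$ vertices lie on occurring members of $\mathcal C$. Fix such a pairing $\omega$.

Call two vertices *close* if they are within distance three in $\omega$, or within distance $L+2$ along a factor. Each vertex is close to at most $k^7$ others. Call an obstacle *clean* if no two of its vertices are close and none lies on an occurring member of $\mathcal C$. The preceding bounds show that the probabilities of the clean obstacles sum to $\lambda-o(1)$, uniformly in $\omega$.

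*Step 3. Forcing.* For an obstacle $\alpha$, form $\omega^\alpha$ by inserting its edges one at a time, each time joining the two displaced partners to each other. For uniform $\omega$, this has the law of the pairing conditioned on $\alpha$.

We claim that if $\alpha$ is clean for $\omega$, it is the only new obstacle. Its vertices are at mutual distance greater than three and lie on no cycle of length at most three. So no other loop or double edge is created. In each factor, deleting the displaced edges leaves untouched cycles, single vertices of $\alpha$, and paths with more than $L$ edges. A new cycle of length at most $L$ in that factor can therefore use only vertices of $\alpha$, and must equal $\alpha$. Thus $\xi(\omega^\alpha)\le\xi(\omega)+1$.

We finish as in the usual proof of Janson's inequality. For $f(z)=\mathbb Ez^\xi$ and $0<z\le1$,
$$f'(z)=\sum_\alpha\mathbb P(\alpha)\,\mathbb Ez^{\xi(\omega^\alpha)-1}\ge(\lambda-o(1))\big(f(z)-e^{-t}\big).$$
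Integrating gives $f(0)\le e^{-\lambda+o(1)}+e^{-t}=e^{-\lambda+o(1)}$. ∎

*Proof of Theorem 4.* By Lemma 15, the noncentral $\rho$ and the atypical $\sigma$ contribute at most
$$n^ke^{k^2/4}\big(e^{-k^3/20}+e^{k^4-n^{0.1}}\big)=o(1)$$
to (16). The weight $w$ is constant on orbits. By Lemmas 16 and 17, the average of $q$ on each remaining orbit is at most $(1+o(1))n^{-k}e^{-k^2/4+k-1/2}$. Hence (16) is at most
$$(1+o(1))\,e^{-1/4}\,\mathbb E[w;\text{central}]+o(1)\le1+o(1).$$
The reverse inequality follows from Cauchy–Schwarz. ∎

## References

[1] N. Alon and Y. Roichman. Random Cayley graphs and expanders. *Random Structures Algorithms* 5 (1994).

[2] R. Bauerschmidt, J. Huang, A. Knowles and H.-T. Yau. Edge rigidity and universality of random regular graphs of intermediate degree. *Geom. Funct. Anal.* 30 (2020).

[3] G. Boccara. Nombre de représentations d'une permutation comme produit de deux cycles de longueurs données. *Discrete Math.* 29 (1980).

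[4] L. M. Brégman. Some properties of nonnegative matrices and their permanents. *Soviet Math. Dokl.* 14 (1973).

[5] A. Bristiel and P. Caputo. Entropy inequalities for random walks and permutations. *Ann. Inst. Henri Poincaré Probab. Stat.* 60 (2024). arXiv:2109.06009.

[6] P.-G. de Gennes. Exponents for the excluded volume problem as derived by the Wilson method. *Phys. Lett. A* 38 (1972).

[7] A. Divoux and S. Wang. The maximum number of Hamiltonian cycles in tournaments. arXiv:2610.23755.

[8] A. Ferber, E. Long and B. Sudakov. Counting Hamilton decompositions of oriented graphs. *Int. Math. Res. Not.* (2018).

[9] R. Glebov, Z. Luria and B. Sudakov. The number of Hamiltonian decompositions of regular graphs. *Israel J. Math.* 222 (2017).

[10] C. D. Godsil and B. D. McKay. Asymptotic enumeration of Latin rectangles. *J. Combin. Theory Ser. B* 48 (1990).

[11] Z. Harchaoui, L. Liu and S. Pal. Asymptotics of discrete Schrödinger bridges via chaos decomposition. arXiv:2011.08963.

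[12] M. Hasheminezhad and B. D. McKay. Factorisation of the complete graph into spanning regular factors. *Adv. Appl. Math.* 146 (2023).

[13] M. Isaev, B. D. McKay, A. Southwell and M. Zhukovskii. Sprinkling with random regular graphs. *Electron. J. Probab.* 30 (2025).

[14] S. Janson. Random regular graphs: asymptotic distributions and contiguity. *Combin. Probab. Comput.* 4 (1995).

[15] J. H. Kim and N. C. Wormald. Random matchings which induce Hamilton cycles, and Hamiltonian decompositions of random regular graphs. *J. Combin. Theory Ser. B* 81 (2001).

[16] R. Kotecký and D. Preiss. Cluster expansion for abstract polymer models. *Comm. Math. Phys.* 103 (1986).

[17] D. Kühn and D. Osthus. Hamilton decompositions of regular expanders: applications. *J. Combin. Theory Ser. B* 104 (2014).

[18] E. Li. The Godsil–McKay asymptotic for Latin rectangles in the sublinear range of Erdős Problem 725. arXiv:2608.01671.

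[19] A. Liebenau and N. Wormald. Asymptotic enumeration of graphs by degree sequence, and the degree sequence of a random graph. *J. Eur. Math. Soc.* 26 (2024).

[20] É. Lucas. *Récréations mathématiques*, vol. II. Gauthier-Villars (1883).

[21] P. McCullagh. An asymptotic approximation for the permanent of a doubly stochastic matrix. *J. Stat. Comput. Simul.* 84 (2014).

[22] B. D. McKay. Asymptotics for symmetric 0–1 matrices with prescribed row sums. *Ars Combin.* 19A (1985).

[23] B. D. McKay and I. M. Wanless. Most Latin squares have many subsquares. *J. Combin. Theory Ser. A* 86 (1999).

[24] B. D. McKay and N. C. Wormald. Asymptotic enumeration by degree sequence of graphs of high degree. *European J. Combin.* 11 (1990).

[25] R. W. Robinson and N. C. Wormald. Almost all regular graphs are Hamiltonian. *Random Structures Algorithms* 5 (1994).

[26] A. Sah and M. Sawhney. Subgraph distributions in dense random regular graphs. *Compos. Math.* 159 (2023).

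[27] J. A. Tropp. User-friendly tail bounds for sums of random matrices. *Found. Comput. Math.* 12 (2012).
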